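\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\FF{\mathbb F}\def\EE{\mathbb E}
\def\g{\mathbf g}\def\N{\mathcal N}\def\U{\mathcal U}\def\V{\mathcal V}\def\W{\mathcal W}

\begin{document}

\title[]{A power saving for cubic exponential sums \\ with modular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove that the coefficients of a holomorphic Hecke eigenform of level one are orthogonal to all polynomial phases of degree at most three, with a uniform power saving. As an application we bound the corresponding sums over primes and with the modular M\"obius function.

\section{Introduction}

Let $f(z)=\sum\lambda_f(n)n^{(\kappa-1)/2}e(nz)$ be a normalized cuspidal Hecke eigenform of weight $\kappa$ for $\Gamma=SL_2(\ZZ)$, where $e(z)=e^{2\pi iz}$. For a real polynomial $P$ put
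\[
S_a(x,P)=\sum_{n\leq x}a(n)e(P(n)).
\]
A theorem of Pitt \cite{Pit} gives $S_{\lambda_f}(x,P)\ll x^{15/16+\epsilon}$ uniformly for quadratic $P$, and Liu-Ren \cite{LR} lowered the exponent to $7/8+\epsilon$. In the linear case Jutila \cite{Jut}, sharpening Wilton's classical bound, proved that
\begin{equation}\label{1-1}
\sum_{n\leq x}\lambda_f(n)e(\alpha n)\ll\sqrt x\quad\text{uniformly in }\alpha.
\end{equation}

From degree three on, the uniform bounds in the literature save at most one logarithm. Cafferata-Perelli-Zaccagnini \cite{CPZ} pointed out the difficulty of extending Pitt's method, and obtained $x\log\log x/\log x$ in every degree by extending the Bourgain-Sarnak-Ziegler theorem. Jiang-L\"u \cite{JL} treated $GL_m$, and He-Wang \cite{HW} reached $x/\log x$, even for nilsequences. This is the limit of arguments based on multiplicativity and size alone, since these do not constrain the signs at the primes in $(x/2,x]$.

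In this paper we obtain a power saving in degree three.

\medskip
{\bf Theorem 1.} {\sl There is an absolute constant $\delta>0$ such that
\[
S_{\lambda_f}(x,P)\ll_f x^{1-\delta}
\]
uniformly for all real polynomials $P$ of degree at most $3$.}

\medskip
Now let $\mu_f(n)$ and $\Lambda_f(n)$ be the Dirichlet coefficients of $1/L(s,f)$ and $-L'(s,f)/L(s,f)$, so that $\Lambda_f(p)=\lambda_f(p)\log p$. For $\mu_f$ the bound in \cite{CPZ} is $x\log\log x/\sqrt{\log x}$. Sums over primes were bounded by Fouvry-Ganguly \cite{FG} in degree one and by Hou-L\"u \cite{HL} in degree two. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer.

\medskip
{\bf Theorem 2.} {\sl There is an absolute constant $c>0$ with the following properties. Let $a=\mu_f$ or $a=\Lambda_f$, and let $P(n)=\alpha_3n^3+\alpha_2n^2+\alpha_1n$ have real coefficients. Then
\[
S_a(x,P)\ll_f xe^{-c\sqrt{\log x}}.
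\]
If $2\leq R\leq x$ and no positive integer $q\leq R$ satisfies $\|q\alpha_j\|\leq Rx^{-j}$ for $j=1,2,3$, then $S_a(x,P)\ll_f xR^{-c}\log^{35}x$.}

\medskip
For instance, $\sum_{p\leq x}\lambda_f(p)e(\sqrt2\,p^3)$ admits a power saving.

The proof of Theorem 1 starts from the square of the sum. On the line $m+n=s$, the phase $P(m)+P(n)$ is only quadratic in $m$. We test $e(P(m)+P(n))$ and $\lambda_f(m)\lambda_f(n)$ against the Jacobi polynomials in $m/s$ of degree up to about $J$, a small power of $x$. This gives two vectors depending on $s$. The first is made of theta sums, and is essentially confined to $J^{O(1)}$ positions. The second is made of the $s$th coefficients of Rankin-Cohen brackets. These are cusp forms of distinct weights, and Dieulefait's theorem \cite{Die} on the automorphy of tensor products makes their coefficients behave like independent random variables. Hence the two vectors are usually almost orthogonal.

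Truncating at degree $J$ replaces the square by a sum of many shifted products. We isolate the unshifted one with an auxiliary prime modulus. Since Dieulefait's theorem needs level one, this is done through a construction with the Legendre symbol on the Hecke tree.

Several ideas are borrowed. Passing from high moments to all sequences of low complexity is the mechanism by which Chowla's conjecture implies Sarnak's \cite{Sar}. Lemma 2.2 is a holomorphic version of the mean value bound of Bernstein-Reznikov \cite{BR}. Detecting a zero shift by divisibility is the idea of the $\delta$-method \cite{DFI}, and our use of mixing follows Venkatesh \cite{Ven}.

The constant $\delta$ is very small and we have not computed it. The method does not reach degree four, where the phase on $m+n=s$ is no longer quadratic.

\section{Proof of Theorem 1}

Below, $x$ is large and $\epsilon>0$ is arbitrarily small. The letters $C$ and $\eta$ denote large and small positive absolute constants, which may change from line to line. Implied constants may depend on $f$ and $\epsilon$, but never on $P$.

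\medskip
{\bf 2.1. Set up.} Write $\lambda=\lambda_f$ and $P(n)=\alpha_3n^3+\alpha_2n^2+\alpha_1n$. Fix a smooth $V$ supported in $[1,4]$ and equal to $1$ on $[2,3]$, and let
\[
S=\sum_n\lambda(n)V(n/x)e(P(n)).
\]
It suffices to prove $S\ll x^{1-\eta}$. Indeed, any interval in $[2x,3x]$ is detected by Fourier inversion, which changes only $\alpha_1$ and costs a factor $\log x$.

We take
\[
J=x^{\delta_1},\qquad Q=J^{\delta_2},\qquad T=x/J,
\]
where $\delta_1,\delta_2>0$ are sufficiently small absolute constants. The symbol $\EE$ stands for $x^{-1}\sum_{2x\leq s\leq8x}$. The coefficient of $m^2$ in $P(m)+P(s-m)$ is $\beta_s=3\alpha_3s+2\alpha_2$, and we put
\[
N(s)=|\{h\in\ZZ:|h|\leq x,\ \|2\beta_sh\|\leq1/x\}|,\qquad\N=\EE\,N(s).
\]
Subdividing both ranges and taking differences, we get
\begin{equation}\label{2-1}
|\{h:|h|\leq3x,\ \|2\beta_sh\|\leq Y/x\}|\ll YN(s)\qquad(Y\geq1).
\end{equation}
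We say that $P$ lies on the major arcs if $\N>Q$, and on the minor arcs otherwise.

\medskip
{\bf 2.2. Major arcs estimates.} Suppose that $\N>Q$, and put $A=6\alpha_3$, $B=4\alpha_2$. There are $\gg xQ$ pairs $(s,h)$ with $2x\leq s\leq8x$, $1\leq h\leq x$ and
\begin{equation}\label{2-2}
\|h(As+B)\|\leq1/x.
\end{equation}
Write $A=a/r+\theta$ with $(a,r)=1$, $r\leq x^2Q^{1/2}$ and $|\theta|\leq(rx^2Q^{1/2})^{-1}$. Subtracting solutions with the same $h$, we see that the number of pairs is
\[
\ll x+x^\epsilon|\{n\leq6x^2:\|An\|\leq2/x\}|\ll x^\epsilon(1+x^2/r)(1+r/x).
\]
This is $\ll x^{1+\epsilon}Q^{1/2}$ if $r\geq xQ^{-1/2}$. Hence $r<xQ^{-1/2}$.

Sort the $h$ according to dyadic ranges $Y\leq h<2Y$ and to $D=(h,r)$. Put $r'=r/D$ and $\Delta=1/x+xY|\theta|$, so that $r\Delta\leq2Q^{-1/2}$. Every solution of \eqref{2-2} satisfies
\[
\|(h/D)as/r'+hB\|\leq16\Delta.
\]
Given $h$, this determines $s$ modulo $r'$ and implies $\|(h/D)rB\|\leq16r'\Delta$. Two solutions $s,s'$ then satisfy $|h\theta(s-s')|\leq2/x$, whence $s-s'\ll1/\Delta$. So each $h$ has $O(1/r'\Delta)$ solutions. Therefore, for some $Y$ and $D$, the number $M$ of positive $h'\leq2Y/D$ with $\|h'rB\|\leq16r'\Delta$ satisfies
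\[
M\gg x^{1-\epsilon}Qr'\Delta.
\]

These $h'$ give $M$ points of a unimodular lattice in a symmetric box of area $O(xr'\Delta)$. A symmetric box whose lattice points span the plane contains $O(\text{area})$ of them, so our points are multiples of one vector. Thus some positive $h_1\leq2Y/DM$ has $\|h_1rB\|\leq16r'\Delta/M$. The integer $h_0=h_1r$ is $\ll x^{\epsilon-1}Y/Q\Delta$, and consequently
\[
h_0\ll x^{1+\epsilon}/Q,\qquad\|h_0A\|\ll x^{\epsilon-2}/Q,\qquad\|h_0B\|\ll x^{\epsilon-1}/Q.
\]

Let $t=2ih_0$ with $1\leq i\leq Q^{2/3}$. For $n\ll x$ we have
\[
P(n+t)-P(n)-P(t)=ih_0An(n+t)+ih_0Bn\equiv O(x^\epsilon Q^{-1/3})\pmod1.
\]
Hence
\[
|S|\leq\Big|\sum_n\lambda(n+t)V(n/x)e(P(n))\Big|+O(x^{1+\epsilon}Q^{-1/3}).
\]
By Parseval's identity and \eqref{1-1}, the squares of the sums on the right add up to $O(x^2)$ as $t$ varies. We conclude that
\begin{equation}\label{2-3}
S\ll x^{1+\epsilon}Q^{-1/3}\quad\text{on the major arcs.}
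\end{equation}

\medskip
{\bf 2.3. Modular coefficients.} Let $H_k$ be the set of normalized eigenforms in $S_k(\Gamma)$. A tuple $\g=(g_1,\dots,g_d)$ with $g_i\in H_{k_i}$ is called {\it regular} if $\sum\varepsilon_i(k_i-1)\neq0$ for every nonzero $\varepsilon\in\{0,\pm1\}^d$. We write $\lambda_\g(s)=\prod\lambda_{g_i}(s)$.

Dieulefait's theorem \cite[Theorem 1.1]{Die} states that {\sl for regular $\g$ there is a self-dual cuspidal automorphic representation $\Pi_\g$ of $GL_{2^d}$ over $\mathbb Q$ whose Galois representations are the tensor products of those of the $g_i$.} See also \cite{ADP} for a more general result.

\medskip
{\bf Lemma 2.1.} {\sl For each $d\geq1$ there is $\eta_d>0$ such that, for any complex numbers $a_\g$ indexed by the regular $d$-tuples with weights at most $x^{\eta_d}$,}
\[
\EE\Big|\sum_\g a_\g\lambda_\g(s)\Big|^2\ll_d x^\epsilon\sum_\g|a_\g|^2.
\]

{\it Proof.} Let $k$ bound the weights. We majorize the range of $s$ by a multiple of $e^{-s/x}$ and expand the square. Pairs in which $\g'$ is a permutation of $\g$ are handled by Deligne's bound. There are $O(k^{2d})$ tuples, so it suffices to prove, for the other pairs, that
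\begin{equation}\label{2-4}
\sum_s\lambda_\g(s)\lambda_{\g'}(s)e^{-s/x}\ll_d k^{O_d(1)}x^{2/3}.
\end{equation}

First we check that $\Pi_\g\not\cong\Pi_{\g'}$. The projective $\ell$-adic representation of a level one eigenform has Zariski dense image in $PGL_2$, by \cite{Rib}. If two of these are conjugate, the linear representations differ by a character which is unramified outside $\ell$ and crystalline at $\ell$. This is a power of the cyclotomic character, and the Hodge-Tate weights show that the forms coincide. By Goursat's lemma, the joint image for $r$ distinct forms is therefore Zariski dense in $PGL_2^r$. By Chebotarev's theorem, $\lambda_\g(p)^2=\lambda_{\g'}(p)^2$ cannot hold for all $p$.

By local-global compatibility \cite[Theorem 2.1.1]{BLGGT}, the unitarily normalized $\Pi_\g$ is unramified at all primes. Its Satake parameters are the products of those of the $g_i$, and its archimedean parameters are $O_d(k)$. Hence $L(z,\Pi_\g\times\Pi_{\g'})$ is entire, and by convexity it is $\ll_d(k+|z|)^{O_d(1)}$ for $\Re z\geq2/3$; see \cite[Chapter 5]{IK}. The series $\sum\lambda_\g(s)\lambda_{\g'}(s)s^{-z}$ is this function times an Euler product whose factors are $1+O_d(p^{-4/3})$ in that half-plane. Mellin inversion gives \eqref{2-4}. \qed

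\medskip
Next we introduce the cusp forms to which Lemma 2.1 will be applied. Consider a finite sum
\[
\Psi(z_1,z_2)=\sum h(z_1)h'(z_2),\qquad h,h'\in S_\kappa(\Gamma(M)),\quad M\leq x,
\]
which we identify with the tensor $\sum h\otimes h'$. We call $\Psi$ {\it admissible} if it is invariant under the diagonal action of $\Gamma$ and $(\Im z_1\Im z_2)^{\kappa/2}|\Psi|\leq1$. In that case
\[
\Psi=\sum_{s\geq1}\sum_{m+n=s}\widehat\Psi(m,n)e(mz_1+nz_2),\qquad\widehat\Psi(m,n)\ll(mn)^{\kappa/2},
\]
where $s\in\ZZ$ and $m,n\in M^{-1}\ZZ$ are positive.

Let $p_j$, $j\geq0$, be the orthonormal polynomials for $d\nu=(\xi(1-\xi))^{\kappa-1}d\xi$ on $[0,1]$, and put
\[
X_j(s)=s^{1/2-\kappa}\sum_{m+n=s}\widehat\Psi(m,n)p_j(m/s).
\]
Up to a constant, $(m+n)^jp_j(m/(m+n))$ equals
\[
\sum_i(-1)^i\binom{j+\kappa-1}{j-i}\binom{j+\kappa-1}{i}m^in^{j-i}.
\]
This is the symbol of the $j$th Rankin-Cohen bracket, which is $SL_2(\RR)$-equivariant \cite{Coh}. Hence $\sum_s s^{\kappa+j-1/2}X_j(s)e(sz)$ belongs to $S_{2\kappa+2j}(\Gamma)$, and we may write
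\begin{equation}\label{2-5}
X_j(s)=\sum_{g\in H_{2\kappa+2j}}c_g\lambda_g(s),\qquad\sigma_j^2=\sum_{g\in H_{2\kappa+2j}}|c_g|^2.
\end{equation}

{\bf Lemma 2.2.} {\sl For admissible $\Psi$ and $Y\geq2$ we have $\sum_{j\leq Y}\sigma_j^2\ll Y\log Y$.}

\medskip
{\it Proof.} For $y>0$ define a non-negative Hermitian form on polynomials in two variables by
\[
\mathcal E(R)=y^{2\kappa}\sum_se^{-4\pi sy}\Big|\sum_{m+n=s}\widehat\Psi(m,n)R(4\pi my,4\pi ny)\Big|^2.
\]
Let $L_a$ be the Laguerre polynomials, $\sum L_a(r)w^a=(1-w)^{-\kappa}e^{-rw/(1-w)}$. Evaluate $\Psi$ at the points $z_l=u+iy(1+w_l)/(1-w_l)$, where $|w_l|=\rho_l<1$. Their imaginary parts are $y(1-\rho_l^2)/|1-w_l|^2$. The bound on $\Psi$ and Parseval's identity in $u,w_1,w_2$ give
\[
\sum_{a,b}\rho_1^{2a}\rho_2^{2b}\,\mathcal E(L_a\otimes L_b)\leq(1-\rho_1^2)^{-\kappa}(1-\rho_2^2)^{-\kappa}.
\]
The $L_a\otimes L_b$ are orthogonal for the measure $(r_1r_2)^{\kappa-1}e^{-r_1-r_2}dr_1dr_2$, with squared norms $\asymp((a+1)(b+1))^{\kappa-1}$. On a dyadic block $a+1\asymp A_1$, $b+1\asymp A_2$ we choose $1-\rho_l^2\asymp1/A_l$. The block then contributes $O(A_1A_2)$ to the trace of $\mathcal E$. So the trace on polynomials of degree at most $2Y$ is $O(Y^2)$.

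Another orthonormal system is $r^jp_j(r_1/r)L_{j,l}(r)$. Here $r=r_1+r_2$, and $L_{j,l}$ is the orthonormal polynomial of degree $l$ for $r^{2\kappa+2j-1}e^{-r}dr$. As $y\to0$, the Rankin-Selberg asymptotic formula shows that $\mathcal E$ of this polynomial tends to
\[
\frac1{(4\pi)^{2\kappa}\zeta(2)}\sum_{g\in H_{2\kappa+2j}}|c_g|^2L(1,\mathrm{sym}^2g).
\]
Sum over $j,l\leq Y$ and use $L(1,\mathrm{sym}^2g)\gg1/\log k$ for $g\in H_k$; see the appendix to \cite{HoL}. \qed

\medskip
{\bf 2.4. Quadratic Weyl sums.} Fix an even real smooth function $w_0$, supported in $[-1,1]$, with $w_0(0)=1$ and $\widehat{w_0}\geq0$. Put $w=w_0^2$ and
\[
W(t)=V(t)t^{(1-\kappa)/2}e^{2\pi t},\qquad W_s(m)=W(m/x)W((s-m)/x).
\]
Let $P_1$ and $P_2$ differ from $P$ by linear terms. For $2x\leq s\leq8x$ define
\[
\Theta_s(\xi)=\sum_{m\in\ZZ}W_s(m)e(P_1(m)+P_2(s-m))\,w\Big(\frac{\xi s-m}T\Big).
\]
This function is supported in $[1/6,5/6]$, and the phase is a quadratic polynomial in $m$ with leading coefficient $\beta_s$. With $J_1=J^{1+\epsilon}$, let $\psi(s)$ be the vector with entries
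\[
\psi_j(s)=(TN(s))^{-1/2}\int_0^1\Theta_sp_j\,d\nu,\qquad0\leq j\leq J_1.
\]

{\bf Lemma 2.3.} {\sl We have $\|\psi(s)\|_2\ll1$ and $\|\psi(s)\|_\infty\ll x^\epsilon J^{-1/6}$. Moreover, for an absolute constant $C_0\geq1$, there is a set $\U$ of $O(J^{C_0})$ of these vectors such that every $\psi(s)$ with $N(s)\leq J^2$ is within Euclidean distance $1/J$ of $\U$.}

\medskip
{\it Proof.} Repeated partial summation and \eqref{2-1} give
\begin{equation}\label{2-6}
\sum_h\Big|\sum_mW_s(m)W_s(m+h)e(2\beta_shm)\Big|\ll x\sum_{|h|\leq3x}(1+x\|2\beta_sh\|)^{-2}\ll xN(s).
\end{equation}
Expanding the square we deduce $\int|\Theta_s|^2d\xi\ll TN(s)$. The first bound follows from Bessel's inequality.

For the second bound, substitute $\xi=(m+vT)/s$. We get $\int\Theta_sp_jd\nu\ll J^{-1}\max_{|v|\leq1}|Z_j(v)|$, where
\[
Z_j(v)=\sum_mW_s(m)e(P_1(m)+P_2(s-m))\,\tilde p_j\Big(\frac{m+vT}s\Big)
\]
and $\tilde p_j(\xi)=(\xi(1-\xi))^{\kappa-1}p_j(\xi)$. Weyl differencing and Poisson summation give
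\[
|Z_j(v)|^2\ll x\sum_{|h|\leq3x}\sum_{l\in\ZZ}|I_h(s(2\beta_sh-l))|,
\]
\[
I_h(\zeta)=\int A_h(\xi)p_j(\xi)p_j(\xi+h/s)e(\zeta\xi)\,d\xi.
\]
Here $A_h$ has bounded derivatives, and $\xi,\xi+h/s\in[1/6,5/6]$ on its support.

On compact subintervals of $(0,1)$, Darboux's formula \cite[Theorem 8.21.8]{Sze} reads
\[
p_j(\xi)=A^*(\xi)\cos(j'\vartheta(\xi)+\gamma)+O(1/j'),\qquad j'=j+\kappa-\tfrac12,
\]
with $A^*$ smooth, $\gamma$ constant and $\vartheta(\xi)=\arccos(2\xi-1)$. By Bernstein's inequality $p_j^{(l)}\ll_l(j')^l$ there, so $I_h(\zeta)$ decays faster than any power beyond $|\zeta|=j'x^\epsilon$.

Note that $\vartheta'''$ never vanishes. The phases $j'(\vartheta(\xi+h/s)+\vartheta(\xi))$ therefore contribute $O((j')^{-1/3})$ to $I_h(\zeta)$, by the third derivative test. The phases $j'(\vartheta(\xi+h/s)-\vartheta(\xi))$ have first derivative $O(j'|h|/s)$ and second derivative $\asymp j'|h|/s$ in absolute value. By the first or second derivative test, they contribute $O((1+|\zeta|)^{-1/2})$. Thus $I_h(\zeta)\ll x^\epsilon(1+|\zeta|)^{-1/3}$ for $|\zeta|\leq j'x^\epsilon$. Now \eqref{2-1} yields $|Z_j(v)|^2\ll x^{1+\epsilon}J^{2/3}N(s)$, which gives the second bound.

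Finally, let $N(s)\leq J^2$ and $H=4J^2$. Write $\beta_s=a/r+\beta$ with $(a,r)=1$, $r\leq xH$ and $|\beta|\leq1/rxH$. If $r\leq x/H$, then all $h=ir$ with $|i|\leq H/2$ are counted by $N(s)$, which is impossible. Hence $1/H\leq x/r\leq H$ and $|\beta|\leq x^{-2}$.

Apply Poisson summation modulo $r$ to $\Theta_s$. The Gauss sums $\mathfrak g(l)=\sum_{b\bmod r}e((ab^2+lb)/r)$ satisfy $|\mathfrak g(l)|\leq\sqrt{2r}$ and
\[
\mathfrak g(l_0+2l)=e(-\bar a(l^2+l_0l)/r)\,\mathfrak g(l_0).
\]
We separate the two parities, each time choosing $l_0$ nearest to $r$ times the linear coefficient of the phase. Then $x^{-1/2}\Theta_s(\xi)$ is a sum of two expressions
\[
\zeta\sum_{l\in\ZZ}e(\beta'l^2+\gamma'l)\int W(t)W\Big(\frac sx-t\Big)w\Big(J\Big(\frac{\xi s}x-t\Big)\Big)e\Big(\beta x^2t^2+(\theta'-2l)\frac xr t\Big)dt,
\]
with $|\zeta|\leq\sqrt{2H}$, $\beta',\gamma'\in[0,1]$ and $|\theta'|\leq1$.

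Regard $\zeta,\beta',\gamma',\theta',\beta x^2,s/x,x/r$ as free parameters. Integration by parts shows that the integral and its first derivatives in these parameters are $\ll J^C(1+|l|)^{-4}$. So $x^{-1/2}\Theta_s$ lies in the image of a box of bounded dimension and side $O(J^2)$, under a map into $L^\infty[0,1]$ with Lipschitz constant $O(J^C)$. As $N(s)$ takes at most $J^2$ values, the last assertion follows on subdividing the box. \qed

\medskip
{\bf 2.5. Estimating a bilinear form.} Let $\phi(u)=T\widehat{w_0}(Tu)$. This is a probability density with Fourier transform $w_0(t/T)$. For a cusp form $h$ of weight $\kappa$ and any level, put
\[
F_h(u)=x^{-\kappa/2}h(u+i/x),\qquad K_P(u)=x^{-1/2}\sum_nW(n/x)e(P(n)-nu),
\]
\[
\ell_{u,P}(h)=\big((F_hK_P)*\phi\big)(u).
\]
For $\Psi=\sum h\otimes h'$ and linear functionals $\ell,\ell'$ we write $\Psi[\ell,\ell']=\sum\ell(h)\ell'(h')$.

\medskip
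{\bf Lemma 2.4.} {\sl There is an absolute $\eta_0>0$ such that, for admissible $\Psi$ and $P_1,P_2$ as above,}
\[
\int_0^1\Psi[\ell_{u,P_1},\ell_{u,P_2}]\,du\ll x^\epsilon\N J^{-\eta_0}.
\]

{\it Proof.} Inserting the Fourier expansions, we find that the integral equals
\[
x^{-\kappa-1}\sum_{2x\leq s\leq8x}e^{-2\pi s/x}\sum_{m+n=s}\widehat\Psi(m,n)\Theta_s(m/s).
\]
Expand $\Theta_s$ in the $p_j$. Since $\Theta_s^{(l)}\ll_l xJ^l$, the Jacobi differential equation shows that the $j$th coefficient is $\ll_l x(J/j)^l$. Also $p_j\ll(j+1)^\kappa$ on $[0,1]$ and $\sum_m|\widehat\Psi(m,s-m)|\ll x^{\kappa+2}$, so the terms with $j>J_1$ are negligible. Writing $X(s)=(X_j(s))_{j\leq J_1}$, the integral is therefore
\begin{equation}\label{2-7}
\ll J^{-1/2}\,\EE\big(N(s)^{1/2}|\psi(s)\cdot X(s)|\big)+x^{-1}.
\end{equation}

Fix an integer $d\geq6C_0$. We take $\delta_1$ so small that Lemma 2.1 applies, for $1$-tuples and $d$-tuples, to all the weights that occur. By Lemmas 2.1 and 2.2 and Deligne's bound,
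\begin{equation}\label{2-8}
\EE\|X(s)\|_2^2\ll x^\epsilon J,\qquad\|X(s)\|_2\ll x^\epsilon J.
\end{equation}
If $N(s)>J^2$, then $N(s)^{1/2}\leq N(s)/J$. So these $s$ contribute $O(x^\epsilon\N J^{-1/2})$ to \eqref{2-7}.

For $\psi\in\U$ expand $(\psi\cdot X(s))^d$, and let $R_\psi(s)$ be the sum of the terms whose weights $2\kappa+2j_1,\dots,2\kappa+2j_d$ are regular. Lemmas 2.1--2.3 give
\[
\EE|R_\psi(s)|^2\ll x^\epsilon\Big(\sum_j|\psi_j|^2\sigma_j^2\Big)^d\ll x^\epsilon J^{2d/3}.
\]
By H\"older's inequality,
\[
\EE\max_{\psi\in\U}|R_\psi(s)|^{2/d}\ll x^\epsilon J^{2/3+C_0/d}\ll x^\epsilon J^{5/6}.
\]
Every other term satisfies one of fewer than $3^d$ linear relations, and each relation determines one index from the rest. Hence
\[
|(\psi\cdot X)^d-R_\psi|\leq3^d\max_j|\psi_jX_j|\Big(\sum_j|\psi_jX_j|\Big)^{d-1}\ll x^\epsilon J^{-1/6}\|X\|_2^d.
\]
In view of \eqref{2-8} we obtain
\[
\EE\max_{\psi\in\U}|\psi\cdot X(s)|^2\ll x^\epsilon J^{1-1/3d}.
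\]
For $N(s)\leq J^2$ we replace $\psi(s)$ by a nearby element of $\U$, with error $\|X(s)\|_2/J$, and apply the Cauchy-Schwarz inequality in \eqref{2-7}. The lemma follows with $\eta_0=1/6d$. \qed

\medskip
{\bf 2.6. Hecke translates.} We normalize the Petersson product as a mean value, so that it is independent of the level and invariant under $GL_2^+(\mathbb Q)$. Let $f_0=f/\|f\|$, and let $q\in[Q,2Q]$ be a prime with $q\equiv1\pmod4$.

The classes $\Gamma\sigma$, with $\sigma\in GL_2^+(\ZZ[1/q])$ taken modulo scalars, are the vertices of a $(q+1)$-regular tree. Each vertex carries the form $f_0|\sigma$. The inner product of two such forms depends only on the distance between the vertices, since that distance determines the double coset.

Let $o$ be the vertex $\mathrm{diag}(q,1)$. Its neighbours are indexed by $\mathbb P^1(\FF_q)$, and carry the forms
\[
f_b(z)=f_0(z+b/q)\quad(b\in\FF_q),\qquad f_\infty(z)=q^\kappa f_0(q^2z).
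\]
The stabilizer $\mathrm{diag}(q,1)^{-1}\Gamma\,\mathrm{diag}(q,1)$ of $o$ permutes them through the action of $SL_2(\FF_q)$ on $\mathbb P^1(\FF_q)$. Its subgroup $\Gamma_0(q)$ fixes $b=0$. The Hecke relation gives $\|\sum_bf_b\|^2=q\lambda(q)^2$, whence
\begin{equation}\label{2-9}
\langle f_b,f_{b'}\rangle=\rho\ll1/q\qquad(b\neq b').
\end{equation}

Let $\chi$ be the Legendre symbol modulo $q$. For $b,b',c\in\mathbb P^1(\FF_q)$ put
\[
\chi(b,b',c)=\chi\big(\det(b,b')\det(b',c)\det(c,b)\big),
\]
using any representative vectors. This is well defined, symmetric and $SL_2(\FF_q)$-invariant. It equals $\chi((b-b')(b'-c)(c-b))$ at finite points, while $\chi(b,b',\infty)=\chi(b-b')$.

Hence the tensor
\[
\Omega=\sum_{b,b'}\chi(b,b',0)f_b\otimes f_{b'}
\]
is $\Gamma_0(q)$-invariant. We define
\[
\Psi_0=\sum_{\gamma\in\Gamma_0(q)\backslash\Gamma}\Omega|\gamma,\qquad\Psi_c(z_1,z_2)=\Psi_0(z_1+c/q,z_2+c/q)\quad(c\in\FF_q).
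\]
Then $\Psi_0$ is $O(q^3)$ times an admissible tensor. Every $\Psi_c$ lies in $\V\otimes\V$, where $\V$ is spanned by the forms at distance at most $3$ from $o$. Let $\pi_a$ be the functional $\langle\,\cdot\,,f_a\rangle$ on $\V$.

\medskip
{\bf Lemma 2.5.} {\sl Let $a,a'\in\FF_q$ be distinct and put $\Xi=q^{-1}\sum_{c\in\FF_q}\chi(a,a',c)\Psi_c$. For all linear functionals $\ell,\ell'$ on $\V$ we have $\Xi[\ell,\ell']\ll q^{1/2}\|\ell\|\|\ell'\|$ and}
\[
\Xi[\pi_a,\ell]=\ell(f_{a'})+O(q^{-1/2}\|\ell\|),\qquad\Xi[\ell,\pi_{a'}]=\ell(f_a)+O(q^{-1/2}\|\ell\|).
\]

{\it Proof.} Moving $c$ to $\infty$, we see that the matrix $(\chi(b,b',c))_{b,b'\neq c}$ has zero row and column sums and norm $\sqrt q$. Thus $\Omega\in\W\otimes\W$, where
\[
\W=\Big\{\sum_{b\neq0}t_bf_b:\sum t_b=0\Big\}.
\]
By \eqref{2-9}, the squared norm on $\W$ is $(1-\rho)\sum|t_b|^2$.

The cosets $\gamma$ correspond to the $q+1$ branches of the tree at the vertex of $f_0$. A vertex at distance $2$ from $f_0$, in a branch not containing $o$, is at distance $4$ from every $f_b$ with $b\neq0$. Its form is therefore orthogonal to $\W$. So the spaces $\W|\gamma$ are mutually orthogonal, and $\Psi_c[\ell,\ell']\ll q^{1/2}\|\ell\|\|\ell'\|$. This proves the first bound.

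For the same reason, if $c\neq a$ then $\pi_a$ annihilates all branches of $\Psi_c$ except the one containing $o$. Hence
\[
\Psi_c[\pi_a,\ell]=(1-\rho)\sum_b\chi(a,b,c)\ell(f_b).
\]
Now $q^{-1}\sum_{c\in\FF_q}\chi(a,a',c)\chi(a,b,c)$ equals $1-2/q$ for $b=a'$. For all other $b$ it is $O(1/q)$, because $\sum_c\chi((a'-c)(b-c))=-1$ for finite $b\neq a'$, and $\sum_c\chi(a'-c)=0$. By \eqref{2-9}, a combination of the $f_b$ with coefficients $O(1/q)$ has norm $O(q^{-1/2})$. This gives the second assertion, and the third follows by symmetry. \qed

\medskip
{\bf 2.7. Minor arcs estimates.} From now on $\N\leq Q$, and $q$ runs over the primes considered in Section 2.6.

Let $\mathcal S_q$ be the orthogonal complement of $S_\kappa(\Gamma)$ in $S_\kappa(\Gamma(q^4))$. These spaces are mutually orthogonal, since $\Gamma(q^4)\Gamma(q'^4)=\Gamma$ for $q\neq q'$. Let $E_q(u)$ be the norm of $\ell_{u,P}$ restricted to $\mathcal S_q$. It has period $1$ in $u$.

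\medskip
{\bf Lemma 2.6.} {\sl We have $\sum_q\int_0^1E_q(u)^2du\ll1$.}

\medskip
{\it Proof.} Let $\{h_i\}$ be the union of orthonormal bases of the $\mathcal S_q$; it has $O(Q^C)$ elements. Let $\mathcal G(u)$ be the matrix with entries $((F_{h_i}\overline{F_{h_j}})*\phi)(u)$. Bessel's inequality in $L^2(\phi(u-u')du')$ gives
\[
\sum_qE_q(u)^2\leq\|\mathcal G(u)\|\,(|K_P|^2*\phi)(u).
\]
We have $\int_0^1|K_P|^2\ll1$, and $\int_0^1|K_P|^4\ll\N\leq Q$ by \eqref{2-6}. By the Cauchy-Schwarz inequality, it suffices to show that each entry of $\mathcal G(u)-I$ has mean square
\begin{equation}\label{2-10}
\ll Q^C(J^{-\eta}+J^Cx^{-\eta}).
\end{equation}

We use two standard facts about smooth functions $\Phi_1,\Phi_2$ on $\Gamma(M)\backslash SL_2(\RR)$, equipped with its invariant probability measure; see \cite[Section 9]{Ven}. Put $n(v)=\left(\begin{smallmatrix}1&v\\0&1\end{smallmatrix}\right)$ and $g_u=n(u)\,\mathrm{diag}(x^{-1/2},x^{1/2})$. For an absolute $l$ and uniformly in $M$,
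\[
\int\Phi_1(gg')\Phi_2(g)\,dg=\int\Phi_1\int\Phi_2+O\big(\|g'\|^{-\eta}\|\Phi_1\|_{C^l}\|\Phi_2\|_{C^l}\big),
\]
\[
\frac1M\int_0^M\Phi_1(g_u)\,du=\int\Phi_1+O\big(M^Cx^{-\eta}\|\Phi_1\|_{C^l}\big).
\]
The first is the decay of matrix coefficients given by Selberg's eigenvalue bound. The second follows from it by thickening the closed horocycle of height $2$. The loss is polynomial in $M$, since the injectivity radius along that horocycle is $\gg1$ and $[\Gamma:\Gamma(M)]\leq M^3$.

Let $\Phi$ be the lift of $(\Im z)^\kappa h_i\overline{h_j}-\delta_{ij}$, of level $M\leq(2Q)^8$. It has mean zero and $\|\Phi\|_{C^l}\ll Q^C$, by the trivial sup-norm bounds for cusp forms. Apply the second fact to $\Phi(gn(v))\overline{\Phi(g)}$, and the first to its integral. As $g_un(v)=g_{u+v/x}$, we get
\[
\frac1M\int_0^M\Phi(g_{u+v/x})\overline{\Phi(g_u)}\,du\ll Q^C\big((1+|v|)^{-\eta}+(1+|v|)^Cx^{-\eta}\big).
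\]
We integrate against $x^{-1}(\phi*\phi)(v/x)\,dv$. This has density $O(1/J)$ and decays rapidly beyond $|v|=J$, so we obtain \eqref{2-10}. \qed

\medskip
We can now conclude. Let $G(u)=\ell_{u,P}(f_0)$. Since $F_{f_0}$ is bounded, $\int_0^1|G|^2\ll1$. By the choice of $W$ and $\phi$, the Fourier coefficients of $G$ satisfy
\[
\widehat G(0)=\frac S{x\|f\|},\qquad\widehat G(t)=0\quad\text{for }|t|>T.
\]
For $a\in\FF_q$ let $\ell_{u,a}$ be the functional attached to the polynomial $P(n)-an/q$. A change of variables gives
\begin{equation}\label{2-11}
\ell_{u,a}\big(h(\,\cdot+c/q)\big)=\ell_{u+c/q,\,a-c}(h).
\end{equation}

Let $h\in\V$ be orthogonal to $f_a$. Then $h(\,\cdot-a/q)$ is a combination of forms at distance at most $4$ from $f_0$, and so has level $q^4$. Its projection to $S_\kappa(\Gamma)$ is a multiple of $f_0$, because $f$ is a Hecke eigenform. This projection vanishes by orthogonality, and thus $h(\,\cdot-a/q)\in\mathcal S_q$. By \eqref{2-11}, on $\V$ we therefore have
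\[
\ell_{u,a}=G(u+a/q)\pi_a+\ell^\perp,\qquad\ell^\perp(f_a)=0,\qquad\|\ell^\perp\|\leq E_q(u+a/q).
\]
We insert this decomposition, and its analogue for $a'\neq a$, into Lemma 2.5. Using Lemma 2.6 we obtain
\[
\int_0^1\Xi[\ell_{u,a},\ell_{u,a'}]\,du=\int_0^1G\Big(u+\frac aq\Big)G\Big(u+\frac{a'}q\Big)du+O\Big(q^{-1/2}+q^{1/2}\int_0^1E_q^2\Big).
\]

On the other hand, \eqref{2-11} and Lemma 2.4 give, for every $c$,
\[
\int_0^1\Psi_c[\ell_{u,a},\ell_{u,a'}]\,du=\int_0^1\Psi_0[\ell_{u,a-c},\ell_{u,a'-c}]\,du\ll x^\epsilon Q^4J^{-\eta_0}.
\]
The same bound holds for $\Xi$. Averaging over $a\neq a'$, we arrive at
\[
\sum_{q\mid t}\widehat G(t)\widehat G(-t)\ll Q^{-1/2}+Q^{1/2}\int_0^1E_q^2+x^\epsilon Q^4J^{-\eta_0}.
\]
Finally we average over the $\gg Q/\log Q$ primes $q$. Each $t$ with $0<|t|\leq T$ is divisible by $O(\log x)$ of them. Together with Lemma 2.6, this gives
\[
|S/x|^2\ll x^\epsilon\big(Q^{-1/2}+Q^4J^{-\eta_0}\big).
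\]
For $\delta_2\leq\eta_0/5$ we get $S\ll x^{1+\epsilon}Q^{-1/4}$ on the minor arcs. In view of \eqref{2-3}, Theorem 1 follows. \qed

\section{Proof of Theorem 2}

{\bf 3.1. Minor arcs estimates.} We prove the second assertion first, and may assume that $R$ is large. Write $\mu=\mu_f$, and let the subscripts $\leq$ and $>$ denote restriction to $n\leq x^{1/3}$ and $n>x^{1/3}$. The convolution $b=a*\lambda$ is the indicator of $n=1$ if $a=\mu_f$, and is $\lambda\log$ if $a=\Lambda_f$. Vaughan's identity reads
\[
a=a_\leq+\mu_\leq*b-\mu_\leq*a_\leq*\lambda+a_>*(\mu_>*\lambda).
\]
Since $P(mn)$ has degree at most $3$ in $n$, Theorem 1 and partial summation show that the first three terms contribute $O(x^{1-\delta/3+\epsilon})$ to $S_a(x,P)$.

For the last term we use Proposition 2.2 of Matom\"aki-Shao \cite{MS} with $H=N$. After expanding the polynomial about $0$, it gives the following statement, where $\tau_k$ is the $k$-fold divisor function. Let $N$ be an integer, $0<\rho<1/2$, $\rho^{-C}\leq M\leq\rho^CN$, $|u_l|\leq\tau_5(l)$ and $|v_m|\leq\tau_3(m)$. If
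\[
\Big|\sum_{\substack{M<m\leq2M\\N<lm\leq2N}}u_lv_me(P(lm))\Big|\geq\rho N\log^{32}N,
\]
then some positive integer $q\leq\rho^{-C}$ satisfies $\|q\alpha_j\|\leq\rho^{-C}N^{-j}$ for $j=1,2,3$.

We take $u=\mu_>*\lambda$, $v=a_>/(2\log x)$ and $\rho=R^{-\eta}$. The terms with $lm\ll\rho x$ contribute $O(\rho x\log^6x)$. The rest splits into dyadic ranges with $N\geq\rho x$ and $x^{1/3}\ll M\ll Nx^{-1/3}$. For small $\eta$ the statement applies to each range, and its conclusion would contradict the hypothesis on $P$. Hence the last term contributes $O(\rho x\log^{35}x)$, as required.

\medskip
{\bf 3.2. Major arcs estimates.} By \cite[Lemma 3.2]{CPZ} for $\mu_f$, and by \cite[Theorem 4.1]{FG} for $\Lambda_f$, there is an absolute $c_1>0$ such that
\[
\sum_{\substack{n\leq y\\n\equiv r\ (\mathrm{mod}\ q)}}a(n)\ll\sqrt q\,xe^{-c_1\sqrt{\log x}}\qquad(y\leq x),
\]
uniformly in $q$ and $r$. Choose $R=e^{c_1\sqrt{\log x}/5}$. Suppose that some $q\leq R$ satisfies $\|q\alpha_j\|\leq Rx^{-j}$ for $j=1,2,3$. Splitting into classes modulo $q$ and summing by parts, we get
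\[
S_a(x,P)\ll R^{5/2}xe^{-c_1\sqrt{\log x}}.
\]
If there is no such $q$, Section 3.1 applies. In both cases the first assertion of Theorem 2 follows. \qed

\begin{thebibliography}{99}

\bibitem{ADP} S.Arias-de-Reyna, L.Dieulefait, J.P\'erez - {\sl Automorphy of $GL_2\otimes GL_n$ in the self-dual case} - arXiv:1611.06918.

\bibitem{BLGGT} T.Barnet-Lamb, T.Gee, D.Geraghty, R.Taylor - {\sl Potential automorphy and change of weight} - Ann. of Math. {\bf 179} (2014), 501--609.

\bibitem{BR} J.Bernstein, A.Reznikov - {\sl Estimates of automorphic functions} - Mosc. Math. J. {\bf 4} (2004), 19--37.

\bibitem{CPZ} M.Cafferata, A.Perelli, A.Zaccagnini - {\sl An extension of the Bourgain-Sarnak-Ziegler theorem with modular applications} - Q. J. Math. {\bf 71} (2020).

\bibitem{Coh} H.Cohen - {\sl Sums involving the values at negative integers of $L$-functions of quadratic characters} - Math. Ann. {\bf 217} (1975), 271--285.

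\bibitem{Die} L.V.Dieulefait - {\sl Automorphy of $m$-fold tensor products of $GL(2)$} - Rev. Mat. Iberoam. {\bf 36} (2020), 407--434.

\bibitem{DFI} W.Duke, J.Friedlander, H.Iwaniec - {\sl Bounds for automorphic $L$-functions} - Invent. Math. {\bf 112} (1993), 1--8.

\bibitem{FG} \'E.Fouvry, S.Ganguly - {\sl Strong orthogonality between the M\"obius function, additive characters and Fourier coefficients of cusp forms} - Compos. Math. {\bf 150} (2014), 763--797.

\bibitem{HW} X.He, M.Wang - {\sl Discorrelation of multiplicative functions with nilsequences and its application on coefficients of automorphic $L$-functions} - arXiv:2110.11699.

\bibitem{HoL} J.Hoffstein, P.Lockhart - {\sl Coefficients of Maass forms and the Siegel zero}, with an appendix by D.Goldfeld, J.Hoffstein and D.Lieman - Ann. of Math. {\bf 140} (1994), 161--181.

\bibitem{HL} F.Hou, G.L\"u - {\sl Oscillations of Fourier coefficients of cusp forms over primes} - J. Number Theory {\bf 159} (2016).

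\bibitem{IK} H.Iwaniec, E.Kowalski - {\sl Analytic Number Theory} - Amer. Math. Soc., 2004.

\bibitem{JL} Y.Jiang, G.L\"u - {\sl The generalized Bourgain-Sarnak-Ziegler criterion and its application to additively twisted sums on $GL_m$} - Sci. China Math. {\bf 64} (2021).

\bibitem{Jut} M.Jutila - {\sl On exponential sums involving the Ramanujan function} - Proc. Indian Acad. Sci. Math. Sci. {\bf 97} (1987), 157--166.

\bibitem{LR} K.Liu, X.Ren - {\sl On exponential sums involving Fourier coefficients of cusp forms} - J. Number Theory {\bf 132} (2012), 171--181.

\bibitem{MS} K.Matom\"aki, X.Shao - {\sl Discorrelation between primes in short intervals and polynomial phases} - Int. Math. Res. Not. (2021); arXiv:1902.04708.

\bibitem{Pit} N.J.E.Pitt - {\sl On cusp form coefficients in exponential sums} - Q. J. Math. {\bf 52} (2001), 485--497.

\bibitem{Rib} K.A.Ribet - {\sl On $\ell$-adic representations attached to modular forms} - Invent. Math. {\bf 28} (1975), 245--275.

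\bibitem{Sar} P.Sarnak - {\sl Three lectures on the M\"obius function, randomness and dynamics} - Institute for Advanced Study, 2011.

\bibitem{Sze} G.Szeg\H o - {\sl Orthogonal Polynomials} - 4th ed., Amer. Math. Soc., 1975.

\bibitem{Ven} A.Venkatesh - {\sl Sparse equidistribution problems, period bounds and subconvexity} - Ann. of Math. {\bf 172} (2010), 989--1094.

\end{thebibliography}

\end{document}
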